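\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\univ}[1]{\mathcal{U}(#1)}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\GK}{GKdim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
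\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Restrictions of finite length, Whittaker pairs and open orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi$ be an irreducible unitary representation of a real algebraic group $G$, and let $H$ be an arbitrary algebraic subgroup.
We prove that $\pi|_H$ is a finite direct sum of irreducible representations whenever the complexification of $H$ has an open dense orbit in the coadjoint orbit attached to $\pi$.
We also determine the orbits attached to the summands.
For reductive $G$, the orbit of $\pi$ is the nilpotent orbit defined by its annihilator.
This extends the finiteness part of Kirillov's conjecture on the mirabolic subgroup of $\mathrm{GL}(n)$ to all pairs $(G,H)$, with no classification of unitary representations.

The main tool is a monotonicity formula for microlocal masses.
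It attaches a unitary representation to every Whittaker pair, gives an exact wall-crossing formula for these representations, and leads to a Howe--Moore theorem for degenerate Whittaker models.
\end{abstract}

\section{Introduction}

This paper deals with restrictions of irreducible unitary representations to subgroups that need not be reductive.
We show that one geometric condition, the existence of an open orbit in a coadjoint orbit, forces the restriction to have finite length.

Two known results motivate the problem.
Let $\pi$ be an irreducible unitary representation of a connected real reductive group $G$.
The associated variety of its annihilator is the closure of a nilpotent orbit $\OO\subset\g_\CC^*$.
For a reductive algebraic subgroup $H$, M. Kitagawa \cite{Ki} proved that $\pi|_H$ has uniformly bounded multiplicities if and only if $H_\CC$ acts coisotropically on $\OO$.
His proof goes through the algebra $\univ{\g}^H$.
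If $H$ is parabolic, this algebra is just the center of $\univ{\g}$ and says nothing about the restriction.

The other result is Kirillov's conjecture: an irreducible unitary representation of $\mathrm{GL}(n)$ remains irreducible on the mirabolic subgroup.
It was proved by J. Bernstein \cite{Be} over $p$-adic fields, by S. Sahi \cite{Sa} over $\CC$, and by E. M. Baruch \cite{Ba} over $\RR$ and $\CC$.
The orbit method explains it by the fact that the mirabolic subgroup has an open orbit in every coadjoint orbit; see \cite{LY,Zh}.
The known proofs use invariant distributions or classifications that are special to $\mathrm{GL}(n)$.

We shall prove that the geometric condition alone implies finiteness.
Write $\pr_{\lie h}$ for the restriction of linear forms to $\lie h_\CC$.

\begin{theorem}\label{thm:reductive}
Let $\pi$ be an irreducible unitary representation of a connected real reductive group $G$ with nilpotent orbit $\OO$, and let $H$ be any algebraic subgroup.
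If $H_\CC$ has an open orbit in $\OO$, then $\pi|_H$ is a finite direct sum of irreducible representations.
\end{theorem}

The condition says that $\g_\CC=\lie h_\CC+\g_\CC^x$ for some $x\in\OO$, so it does not depend on the real form.
For a parabolic subgroup $H$, it says that the centralizer of $x$ has an open orbit in $G_\CC/H_\CC$.
For example, it holds for every $\pi$ if $G=\mathrm{SL}(n)$ and $H$ stabilizes a line.
It holds for every parabolic subgroup if $\OO$ is spherical.
By Witt's theorem for $\CC[x]$-modules, it also holds if $G=\mathrm{SO}_0(p,q)$, $H$ stabilizes an isotropic line, and $x^3=0$ on $\CC^{p+q}$.

The proof requires non-reductive groups $G$ as well.
Duflo's theory attaches a complex coadjoint orbit $\Omega(\pi)$ to every irreducible unitary representation of a Nash group, and $\Omega(\pi)=\OO$ in the reductive case (Section \ref{sect:Mackey}).
Theorem \ref{thm:reductive} is a special case of our main theorem.

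\begin{theorem}\label{thm:main}
Let $G$ be a Nash group, $H$ a Nash subgroup and $\pi$ an irreducible unitary representation of $G$.
Suppose that
\[
\Omega^\circ:=\{x\in\Omega(\pi):\ad^*(\lie h_\CC)x=\ad^*(\g_\CC)x\}
\]
is dense in $\Omega(\pi)$.
Then $\pi|_H$ is a finite direct sum of irreducible representations $\sigma$, and each of them satisfies $\Omega(\sigma)\subset\pr_{\lie h}(\Omega^\circ)$.
\end{theorem}

Let us outline the proof.
The essential case is that of a parabolic subgroup of a reductive group.
Mackey theory decomposes the restriction along a sequence of abelian unipotent subquotients.
At each step the spectral measure might charge a degenerate character, where the multiplicities are uncontrolled.
At the first step one can use the Howe--Moore theorem \cite{HM} against this.
At later steps there need not be a semisimple group acting, and we need a replacement.

A \emph{Whittaker pair} $(S,\ph)$ consists of $S,\ph\in\g$ such that $\ad S$ is diagonalizable over $\RR$ and $[S,\ph]=-2\ph$.
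Let $\g_k$ be the eigenspaces of $\ad S$, and put
\[
\cl X(S,\ph):=\overline{\OO}\cap(\ph+\g_{>-2,\CC}),\qquad
D(S,\ph):=\dim\OO-\sum_{k\geq0}\dim[\g_{-k},\ph].
\]
We always have $\dim\cl X(S,\ph)\leq D(S,\ph)$.
For a smooth vector $u$, we measure the microlocal mass of $\pi(\exp(-\lambda S))u$ near $e^{2\lambda}\ph$.
After normalization, this mass is almost decreasing in $\lambda$.
Its limit defines a positive semidefinite Hermitian form $\beta_{S,\ph}$ on a degenerate Whittaker quotient of $\pi$.
The monotonicity holds in two variables at once, and this gives an exact formula for the change of $\beta_{S,\ph}$ when $S$ crosses a wall (Theorem \ref{thm:wall}).
From this formula we deduce the following.

\begin{theorem}\label{thm:vanishing}
If $\dim\cl X(S,\ph)<D(S,\ph)$, then $\beta_{S,\ph}=0$.
\end{theorem}

For $\ph=0$, this is essentially the Howe--Moore theorem for the unipotent group $\exp\g_{\geq2}$.
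For general $\ph$, it excludes degenerate characters at every step.

If $G$ and $H$ are both reductive, Theorem \ref{thm:reductive} follows readily from \cite{Ki}; see also T. Kobayashi \cite[Section 3]{Ko} for restrictions of finite length.
Outside $\mathrm{GL}(n)$, restrictions to parabolic subgroups were studied for representations of low rank by R. Howe \cite{Ho}, J.-S. Li \cite{Li} and H. Salmasian \cite{Sal}, and for $\mathrm{Spin}(N,1)$ by Liu--Oshima--Yu \cite{LOY}.
We do not compute the number of summands, so we do not recover the irreducibility in Baruch's theorem.
Nor do we treat the converse of Theorem \ref{thm:main}, or coisotropic actions without an open orbit.

Several ingredients come from earlier work.
Whittaker pairs go back to M\oe glin--Waldspurger \cite{MW}.
The deformation $S_t=h+tZ$ and the root exchange along it are taken from Gomez--Gourevitch--Sahi \cite{GGS}, who treat smooth models.
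The forms $\beta_{S,\ph}$ are analogous to the regularized Whittaker coefficients of matrix coefficients in \cite{LM}.
We use the operator calculus of Nelson--Venkatesh \cite{NV}, and our monotonicity formula is a positive commutator estimate in that calculus.

Section 2 recalls Mackey theory and defines $\Omega(\pi)$.
In Section 3 we prove the monotonicity and wall-crossing formulas.
In Section 4 we study, by means of finite $W$-algebras, the part that survives all the walls.
The theorems above are proved in Section 5.

\subsection*{Notation and convention}

A Nash group is an almost linear Nash group \cite{Su}, that is, a finite cover of an open subgroup of a real linear algebraic group.
Real reductive groups and algebraic subgroups are understood in this category.
German letters denote real Lie algebras, and $\univ{\g}$ is the enveloping algebra of $\g_\CC$.
Stabilizers in groups are written as subscripts, and $\g^x$ is the centralizer of $x$ in $\g$.
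We write $\cl V(J)$ for the associated variety of an ideal $J$, and put $\dim\emptyset=-\infty$.
Induction is unitary.
Metaplectic double covers are omitted from the notation.

\section{Mackey theory and coadjoint orbits}\label{sect:Mackey}

Let $G$ be a Nash group and $N$ a normal unipotent subgroup.
For $\ell\in\lie n^*$, let $\omega_\ell$ be the Kirillov representation of $N$, extended to $G_\ell\ltimes N$ by the Weil representation.

\begin{fact}[\cite{Du}]\label{fact:Duflo}
The functor $\sigma\mapsto\Ind_{G_\ell N}^G(\sigma\otimes\omega_\ell)$ is an equivalence between the following two categories:
\begin{enumerate}
\item genuine unitary representations of the metaplectic cover of $G_\ell$ on which $N_\ell$ acts by $e^{i\ell}$;
\item unitary representations of $G$ whose restriction to $N$ is concentrated on $G\cdot\omega_\ell$.
\end{enumerate}
Every irreducible unitary representation of $G$ arises in this way for some $\ell$.
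For nested normal unipotent subgroups, the construction can be performed in stages.
\end{fact}

Let $\pi$ be irreducible and $U$ the unipotent radical of $G$.
We define an orbit $\Omega(\pi)\subset\g_\CC^*$ of the Zariski closure of $\Ad(G)$ recursively.
If $U$ acts by a character $e^{i\ell}$, then $\pi=\tau\otimes e^{i\ell}$ for a representation $\tau$ of a Levi factor.
We put $\Omega(\pi)=\ell+\OO_\tau$, where $\OO_\tau$ is the open dense orbit in $\cl V(\Ann\tau)$.
Otherwise, we write $\pi=\Ind_{G_\ell N}^G(\sigma\otimes\omega_\ell)$ with $N=U$, and determine $\Omega(\pi)$ by
\begin{equation}\label{eq:orbit}
x|_{\lie n}=\ell,\quad x|_{\g_\ell}\in\Omega(\sigma)\quad\Longrightarrow\quad x\in\Omega(\pi).
\end{equation}
The forms $x$ with these two restrictions prescribed make up one $N_{\ell,\CC}$-orbit, so this is well defined.

Performing the construction in stages for $N\subset U$ shows, by induction, that \eqref{eq:orbit} holds for every normal unipotent subgroup $N$.
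In Duflo's parametrization $\pi=T_{g,\tau}$, the orbit $\Omega(\pi)$ is that of $g+\OO_\tau$.
It is the union of the orbits attached to the constituents of $\pi$ on a subgroup of finite index.
For reductive groups, it does not change under twisting by a character.

\begin{lemma}\label{lem:parabolic}
Let a connected complex reductive group $L$ act on an affine variety, and let $x$ be a point.
If all homogeneous invariant polynomials of positive degree on $\lie l^*$ vanish on $\lie l_x^\perp$, then $x$ is fixed by $L$.
\end{lemma}

\begin{proof}
Identify $\lie l^*$ with $\lie l$.
The subspace $\lie l_x^\perp$ is isotropic and consists of nilpotent elements.
Hence it is an ideal of $\lie l_x$.
By \cite{BT}, there is a parabolic subalgebra $\lie p$ with $\lie l_x^\perp\subset\lie p^\perp$.
Thus $\lie p\subset\lie l_x$, and the orbit of $x$ is complete.
\end{proof}

\section{Unitary representations attached to Whittaker pairs}

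Until Subsection \ref{subsect:end}, $G$ is connected reductive and $(\pi,\cl H)$ is an irreducible unitary representation with nilpotent orbit $\OO$.
Let $V$ be the space of smooth vectors.
We identify $\g^*$ with $\g$ by an invariant form, and take complexifications of subgroups in the adjoint group.

\subsection{Whittaker pairs}

For a Whittaker pair $(S,\ph)$, let $G_0$ be the centralizer of $S$, and set
\[
U:=\exp\g_{>0},\qquad Q:=G_{0,\ph}\ltimes U,\qquad
\nu(S,\ph):=\sum_{k>0}k\dim[\g_{-k},\ph].
\]
The group $Q_\CC$ acts on $\cl X(S,\ph)$.
The group $G_0$ has finitely many orbits in $\g_{-2}$ \cite{Vi}.

By the graded Jacobson--Morozov theorem, $S=h+Z$, where $(e,h,\ph)$ is an $\lie{sl}_2$-triple (possibly zero) and $Z$ centralizes it.
Conversely, fix such a triple and an element $Z$ centralizing it, with $\ad Z$ diagonalizable over $\RR$.
Let $\g_{i,j}$ be the joint eigenspaces of $(h,Z)$, and put
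\[
S_t:=h+tZ\quad(t\geq0),\qquad L:=Z_G(e,h,\ph,Z).
\]
Objects attached to $(S_t,\ph)$ get the index $t$, and $\g^t_k$ denotes the grading by $S_t$.
We call $t$ \emph{critical} if $t=0$, or if $i+tj\in\{0,1,2\}$ for some $\g_{i,j}\neq0$ with $j\neq0$.
There are finitely many critical values.
For non-critical $t$ we have $Q_t=L\ltimes U_t$.
The index $\infty$ stands for any $t$ larger than all critical values.

Put $\ft:=[e,\g]$, $\cl S:=\ph+\g^e$ and $\cl Y:=\overline\OO\cap\cl S_\CC$.
The variety $\cl Y$ is empty or has pure dimension $\dim\OO-\dim G\ph$.
The map
\[
\Psi\colon\ft\times\cl S\to\g,\qquad\Psi(X,s)=\Ad(\exp X)s
\]
is a local diffeomorphism at $(0,\ph)$.
Bihomogeneous bases of $\ft$ and $\g^e$ give coordinates $y_l$ on a small open cube $B$ around $\ph$.

The flow $e^{-2\lambda}\Ad(\exp(-\lambda S_t))$ fixes $\ph$.
In these coordinates its generator is $E_t=\sum_lc_ly_l\partial_l$.
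Here $c_l=-k$ for a basis vector of $\ft$ of $S_t$-weight $k$, and $c_l=-k-2$ for a basis vector of $\g^e$ of $S_t$-weight $k$.
The sum of the positive $c_l$ belonging to $\ft$ is $\nu_t$.

A polynomial map of vector spaces that intertwines contracting linear flows and is invertible at the origin is an isomorphism.
Hence $\Psi$ induces
\begin{equation}\label{eq:product}
\ft_{>0,\CC}\times\bigl(\cl Y\cap(\ph+\g_{>-2,\CC})\bigr)\simeq\cl X(S,\ph).
\end{equation}
If $\cl Y\neq\emptyset$, then $D(S,\ph)=\dim\ft_{>0}+\dim\cl Y$.
In particular, $\dim\cl X(S,\ph)\leq D(S,\ph)$.

\subsection{Monotonicity}

For $a\in C_c^\infty(\g)$ and $0<\hbar\leq1$, write $a(x)=\int a^\vee(X)e^{i\langle x,X\rangle}dX$ and set
\[
\Op(a):=\int_\g a^\vee(X)\pi(\exp\hbar X)\,dX.
\]
For $X\in\g$, let $x_X$ be the linear function $\langle\cdot,X\rangle$, and let $X\cdot a$ be the derivative of the adjoint action on functions.

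\begin{fact}[{\cite[Part I]{NV}}]\label{fact:Op}
The operators $\Op(a)$ are bounded uniformly in $\hbar$, and $\Op(a)^*=\Op(\bar a)$.
The map $\Op$ is $G$-equivariant, so that $[X,\Op(a)]=\Op(X\cdot a)$.
For every $n$,
\begin{align*}
\Op(a)\Op(a')&=\Op(aa')+\sum_{0<k<n}\hbar^k\Op(a\star_ka')+O(\hbar^n),\\
\Op(x_Xa)v&=-i\hbar\Op(a)Xv+\sum_{0<k<n}\hbar^k\Op(D_ka)v+O\bigl(\hbar^n(\|v\|+\|Xv\|)\bigr),
\end{align*}
where the $\star_k$ are bidifferential operators and the $D_k$ are differential operators.
\end{fact}

In \cite{NV} the integral is cut off near $\hbar X=0$, which changes $\Op(a)$ by $O(\hbar^\infty)$.
By Fact \ref{fact:Op}, if $a'=1$ near the support of $a$, then
\begin{equation}\label{eq:local}
|\langle\Op(a)v,v'\rangle|\leq C\|\Op(a')v\|\,\|\Op(a')v'\|+O(\hbar^\infty)\|v\|\,\|v'\|.
\end{equation}

We call $a\in C_c^\infty(B)$ a \emph{product symbol} if $a=g(X^0)^2\prod_lb_l(y_l)^2$, with the following conventions.
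The function $g$ is a real smooth function of the component $X^0\in\ft_{0,0}$, and the product runs over the other coordinates.
Each $b_l$ is real, even and equal to $1$ near $0$, and $-yb_l(y)b_l'(y)$ is the square of a smooth function.
Any compact subset of $B$ has a neighbourhood on which some product symbol equals $1$.

\begin{lemma}\label{lem:Euler}
Let $\cl N_t$ be the span of the functions $Y\cdot a'$ and $x_Xa'$, where $Y\in\g^t_{<0}$, $X\in\g^t_{<2}$ and $a'\in C_c^\infty(B)$.
\begin{enumerate}
\item If $y_l$ is a coordinate on $\ft^t_{<0}$, then $\partial_lC_c^\infty(B)\subset\cl N_t$.
\item For a product symbol $a$, we have $(E_t+\nu_t)a\equiv-a_+$ modulo $\cl N_t$.
Here $a_+:=-\sum c_ly_l\partial_la$, the sum being over the coordinates on $\g^e$ with $c_l>0$.
The function $a_+$ is a sum of squares.
\end{enumerate}
\end{lemma}

\begin{proof}
The subspace $\Lambda:=\g^t_{\leq-2}$ is defined by the functions $x_X$ with $X\in\g^t_{<2}$.
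So $\cl N_t$ contains every function vanishing on $\Lambda$.
In the chart, $\Lambda$ is defined by $y_l=0$ for $c_l<0$.

Let $y_l$ be a coordinate on $\ft^t_{<0}$.
On $\Lambda$ we can write $\partial_l=\sum_Yf_YY$ with $Y\in\g^t_{<0}$ and smooth $f_Y$, because $\g^t_{<0}$ is an ideal of $\g^t_{\leq0}$.
The vector fields $Y$ preserve the Lebesgue measure of $\Lambda$.
So does $\partial_l$: the Jacobian of the chart on $\Lambda$ is invariant under the flow, and therefore depends only on the coordinates with $c=0$.
Hence $\partial_lf=\sum_YY\cdot(f_Yf)$ on $\Lambda$, which proves (1).

In $(E_t+\nu_t)a$, the terms with $c_l<0$ vanish on $\Lambda$.
The terms belonging to $\ft^t_{<0}$, together with $\nu_ta$, add up to $\sum c_l\partial_l(y_la)$.
The remaining terms give $-a_+$.
\end{proof}

Let $0\leq t_0<t_1$, with no critical value strictly between them.
For $\lambda=(\lambda_0,\lambda_1)\in\RR_{\geq0}^2$ and $u,w\in V$, put
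\begin{gather*}
\hbar:=e^{-2(\lambda_0+\lambda_1)},\qquad u_\lambda:=\pi(\exp(-\lambda_0S_{t_0}-\lambda_1S_{t_1}))u,\\
N_a(\lambda;u,w):=e^{\lambda_0\nu_{t_0}+\lambda_1\nu_{t_1}}\langle\Op(a)u_\lambda,w_\lambda\rangle.
\end{gather*}

\begin{proposition}\label{prop:monotone}
\begin{enumerate}
\item For every $a\in C_c^\infty(B)$, there is a continuous seminorm $p$ on $V$ such that $|N_a(\lambda;u,w)|\leq p(u)p(w)$ for all $\lambda$.
\item For a product symbol $a$, the limit of $N_a(\lambda;u,u)$ as $\min(\lambda_0,\lambda_1)\to\infty$ exists.
Both iterated limits exist and are equal to it.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that for some $k_0,k_1\geq0$ and all $a\in C_c^\infty(B)$ we have
\begin{equation}\label{eq:bootstrap}
|N_a(\lambda;u,w)|\leq p(u)p(w)e^{k_0\lambda_0+k_1\lambda_1},
\end{equation}
with $p$ depending on $a$.
This is trivially true for $k_r=\nu_{t_r}$.
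By Fact \ref{fact:Op}, the same bound holds for $e^{\lambda_0\nu_{t_0}+\lambda_1\nu_{t_1}}\|\Op(a)u_\lambda\|^2$.
Terms $O(\hbar^\infty)$ are harmless, since all other factors grow at most like a power of $\hbar^{-1}$.

Fix $r\in\{0,1\}$.
By equivariance, $\partial N_a/\partial\lambda_r=N_{(E_{t_r}+\nu_{t_r})a}$.
If $X$ has weights $w_0,w_1$ under $S_{t_0},S_{t_1}$, then
$Xu_\lambda=e^{\lambda_0w_0+\lambda_1w_1}(Xu)_\lambda$.
As there is no critical value between $t_0$ and $t_1$, the inequality $w_r<0$ implies $w_{1-r}\leq0$, and $w_r<2$ implies $w_{1-r}\leq2$.
Hence there is $\delta>0$ with the following property.
For bihomogeneous $Y\in\g^{t_r}_{<0}$ and $X\in\g^{t_r}_{<2}$, the vectors $Yu_\lambda$ and $\hbar Xu_\lambda$ are multiples of $(Yu)_\lambda$ and $(Xu)_\lambda$ by scalars at most $e^{-\delta\lambda_r}$.
We take $\delta\leq2$.

By Fact \ref{fact:Op} and \eqref{eq:local}, the bound \eqref{eq:bootstrap} then improves by the factor $e^{-\delta\lambda_r}$ for symbols in $\cl N_{t_r}$.
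For the square of a real symbol, $N$ is non-negative up to an error of the same size.
So Lemma \ref{lem:Euler} gives, for a product symbol $a$,
\begin{equation}\label{eq:monotone}
\frac{\partial}{\partial\lambda_r}N_a(\lambda;u,u)\leq p(u)^2e^{-\delta\lambda_r}e^{k_0\lambda_0+k_1\lambda_1}.
\end{equation}

Integrate from $\lambda_r=0$.
We obtain \eqref{eq:bootstrap} for product symbols and $u=w$, with $k_r$ replaced by $\max(k_r-\delta/2,0)$.
A product symbol is a square, so Fact \ref{fact:Op} and \eqref{eq:local} extend this bound to all $a$, $u$ and $w$.
After finitely many steps we reach $k_0=k_1=0$, which is (1).

Now \eqref{eq:monotone} shows that $N_a(\lambda;u,u)+C(e^{-\delta\lambda_0}+e^{-\delta\lambda_1})$ is non-increasing in each variable for large $C$.
It is bounded, so all the limits in (2) equal its infimum.
\end{proof}

\subsection{The Hermitian forms}

Let $(S,\ph)$ be a Whittaker pair.
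Apply Proposition \ref{prop:monotone} with $S_{t_0}=S$ and $\lambda_1=0$.
Fix, once and for all, a translation invariant mean $\mathrm{LIM}$ on the bounded continuous functions on $\RR_{\geq0}$, and define
\[
\int a\,d\mu_{u,w}:=\mathrm{LIM}_{\lambda_0}\,N_a((\lambda_0,0);u,w).
\]
By Fact \ref{fact:Op}, $\mu_{u,u}$ is non-negative on squares, so it is a positive measure.
The same formula defines $\mu_{u,w}$ on the $G_0$-translates of $B$.
Fact \ref{fact:Op} and the identity $(Xu)_\lambda=e^{-k\lambda_0}Xu_\lambda$ for $X\in\g_k$ give
\begin{equation}\label{eq:equivariance}
\begin{aligned}
\mu_{gu,gw}&=\Ad(g)_*\mu_{u,w}&&(g\in G_0),\qquad&\mu_{nu,nw}&=\mu_{u,w}&&(n\in U),\\
\mu_{Xu,w}&=ix_X\mu_{u,w}&&(X\in\g_2),&\mu_{Xu,w}&=0&&(X\in\g_{>2}).
\end{aligned}
\end{equation}

The measure $\mu_{u,u}$ annihilates $\cl N_{t_0}$.
It also annihilates every $a_+$ in Lemma \ref{lem:Euler}, because $\mathrm{LIM}$ annihilates the derivative of $N_a$.
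Put $\lie s:=\g^e\cap\g_{-2}$.
Varying the functions $b_l$, we see that $\mu_{u,u}$ is supported on $\ft_{\leq0}\times(\ph+\lie s)$ in the chart.

On this set, differentiation in $X\in\ft_{\leq0}$ is a combination of the vector fields of $\g_{\leq0}$ with smooth coefficients.
Those of $\g_{<0}$ annihilate $\mu_{u,w}$.
Those of $\g_0$ send it to sums of measures of the same form.
Hence all derivatives of $\mu_{u,u}$ in $X$ are measures, and
\begin{equation}\label{eq:disintegration}
\mu_{u,u}=dX\otimes m_X\qquad(X\in\ft_{\leq0}).
\end{equation}
Here $m_X$ is a measure on $\ph+\lie s$ that depends smoothly on $X$ in the total variation norm.
By Lemma \ref{lem:Euler} (1), it depends only on the component of $X$ in $\ft_0$.

Let $P^-:=G_0\exp\g_{<0}$.
Since $\cl S\cap G\ph=\{\ph\}$, the function $m_X(\{\ph\})$ is the density of the restriction of $\mu_{u,u}$ to the orbit $P^-\ph$.

\begin{definition}
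We set $\beta_{S,\ph}(u,u):=m_0(\{\ph\})$.
We denote by $\cl F_{S,\ph}$ the Hilbert completion of $V$ for this form, and by $T\colon V\to\cl F_{S,\ph}$ the natural map.
\end{definition}

The form $\beta_{S,\ph}$ is continuous, and is independent of the chart up to a positive factor.
By \eqref{eq:equivariance}, the action of $Q$ on $V$, twisted by a positive character of $G_{0,\ph}$, makes $\cl F_{S,\ph}$ a unitary representation of $Q$.
The subgroup $\exp\g_{\geq2}$ acts on it by the character $e^{i\ph}$.

The measure $\mu_{u,u}$ is carried by finitely many orbits $P^-x$ with $x\in\ph+\lie s$, and these satisfy $\nu(S,x)\geq\nu(S,\ph)$.
If $\nu(S,x)>\nu(S,\ph)$, then $P^-x$ carries no mass, by Proposition \ref{prop:monotone} (1) for $(S,x)$.
If $\nu(S,x)=\nu(S,\ph)$, then the density on $P^-x$ at $x$ is $\beta_{S,x}(u,u)$, up to a positive factor independent of $u$.

\subsection{Wall-crossing}

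Let $c$ be a critical value, and grade $\g$ by $S:=S_c$.
The subscript $+$ (resp.\ $-$) refers to a parameter $t$ slightly larger (resp.\ smaller) than $c$.
Whenever we use $-$, we assume $c>0$.
Let $\g_k^\pm$ be the part of $\g_k$ on which $\pm Z$ is positive, and put
\[
G_0^\pm:=\exp\g_0^\pm,\qquad\fa_\pm:=\ph+\g_{-2}^\pm,\qquad N:=\exp\g_{\geq2}.
\]
Then $U_\pm=G_0^\pm U_c$ and $Q_\pm=LU_\pm$.
The subgroup $N$ is normal in $Q_\pm$, and $Q_\pm$ acts on $\fa_\pm$, which we regard as a set of characters of $N$.

The weights of $h$ are non-negative on $\g^e$ and non-positive on $\g^\ph$.
Hence $\lie s\subset\g_{-2}^-$.
For $c>0$, we also get $\g_0^-\subset\ft$ and $Q_{+,\ph}=Q_c$.
Using the flow of $Z$, we see that $\Psi$ gives isomorphisms
\begin{equation}\label{eq:affine}
\ft_0^+\simeq\fa_+,\qquad\g_0^-\times(\ph+\lie s)\simeq\fa_-.
\end{equation}
In particular $\fa_+=G_0^+\ph$, and every $x\in\fa_-\setminus G_0^-\ph$ satisfies $\dim Gx>\dim G\ph$.

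\begin{theorem}\label{thm:wall}
Up to a positive factor, $\beta_{S_t,\ph}$ is constant on each interval of non-critical values.
We have an isomorphism of unitary representations of $Q_\pm$,
\[
\cl F_\pm\simeq\int^\oplus_{\fa_\pm}\cl F_{S,x}\,dx,\qquad Tu\mapsto(T_{S,x}u)_x.
\]
Here $dx$ is a sum of positive smooth measures on the finitely many manifolds $\fa_\pm\cap G_0x$ with $\nu(S,x)=\nu(S,\ph)$.
The summand belonging to a $Q_\pm$-orbit $Q_\pm x$ of positive measure is $\Ind_{Q_{\pm,x}}^{Q_\pm}\cl F_{S,x}$.
\end{theorem}

\begin{proof}
Take $c$ as one of the numbers $t_0,t_1$ in Proposition \ref{prop:monotone}.
Let $t_0<t<t_1$, let $\mu^t$ be the measure for $(S_t,\ph)$, and let $a$ be a product symbol.
The function $\nu_t$ is affine on $[t_0,t_1]$.
So the double limit in Proposition \ref{prop:monotone} (2) is $\int a\,d\mu^t_{u,u}$.
This integral is therefore independent of $t$, which gives the first assertion.

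Now take the limit in the direction of $c$ first.
We obtain
\begin{equation}\label{eq:blowup}
\int a\,d\mu^t_{u,u}=\lim_{\zeta\to\pm\infty}e^{-\kappa\zeta}\int a\circ\Ad(\exp(-\zeta Z))\,d\mu_{u,u},
\end{equation}
where $\mu=\mu^c$ and $\kappa$ is the trace of $\ad Z$ on $\ft^t_{<0}=\ft_{<0}\oplus\ft_0^\mp$.

We compute the right side in the coordinates $y_l$.
By equivariance, $\Psi$ is a local diffeomorphism and \eqref{eq:disintegration} holds on all translates of the cube under $\exp\RR Z$.
The support of the integrand shrinks in the coordinates of $Z$-weight $j$ with $\zeta j<0$, and widens in those with $\zeta j>0$.
The factor $e^{-\kappa\zeta}$ exactly compensates for the change of Lebesgue measure on $\ft_{<0}\oplus\ft_0^\mp$.

Restrict the widening coordinates of $\ft_0\oplus\lie s$ to be smaller than $r$.
By dominated convergence, the limit then exists.
As $r\to\infty$, it increases to a positive constant times $\int g(X^0)^2k_u(X^0)\,dX^0$, where
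\[
k_u(X^0)=\int_{\ft_0^+}m_{X^0+X}(\{\ph\})\,dX\quad\text{for }+,\qquad
k_u(X^0)=\int_{\g_0^-}m_{X^0+X}(\ph+\lie s)\,dX\quad\text{for }-.
\]

We claim that the omitted part is small uniformly in $\zeta$.
Let $y$ be a point of the support with a widening coordinate at least $r$.
Move it by $\exp\RR Z$ until its largest widening coordinate equals the size $\epsilon$ of the cube.
This takes time at least a constant times $\log r$, and the other coordinates of $\ft_0\oplus\lie s$ are then at most $\epsilon$.
At the new point, the component of $\Psi$ in $\g_{-2}^\pm$ has norm at least $C_1\epsilon-C_2\epsilon^2>0$.
Hence the component of $\Psi(y)$ in $\g_{-2}$ has norm at least $Cr^\delta$, for some $C,\delta>0$.
By \eqref{eq:equivariance}, the omitted part is bounded by $O(r^{-2\delta})$ times the full expressions for the vectors $Xu$, where $X$ runs through a basis of $\g_2$.
These are bounded, which proves the claim.

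Since $g$ is arbitrary, $k_u$ agrees almost everywhere with a constant multiple of the smooth density of $\mu^t_{u,u}$.
It is lower semicontinuous, and hence locally bounded.
The above estimate bounds the tail of the integral $k_u$ by $O(r^{-2\delta})\sum_Xk_{Xu}$.
So $k_u$ is continuous, and we may put $X^0=0$.
By \eqref{eq:affine} and the description of $\mu$ on the orbits $P^-x$,
\[
\beta_\pm(u,u)=\int_{\fa_\pm}\beta_{S,x}(u,u)\,dx.
\]

Thus $\cl F_\pm$ embeds in the direct integral.
Its image is stable under $N$, which acts on the fibers by distinct characters, and $T_{S,x}V$ is dense in each fiber.
Therefore the embedding is surjective.
The last assertion is the imprimitivity theorem.
\end{proof}

The varieties $\cl X$ change in the same way.
The projection to $\g_{-2}$ gives a $Q_{\pm,\CC}$-equivariant map
\begin{equation}\label{eq:fibration}
p_\pm\colon\cl X_\pm\to\fa_{\pm,\CC},\qquad p_\pm^{-1}(x)=\cl X(S,x).
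\end{equation}

\begin{lemma}\label{lem:dimension}
Let $x\in\fa_\pm$ with $\nu(S,x)=\nu(S,\ph)$.
Then $A_x:=\fa_{\pm,\CC}\cap G_{0,\CC}x$ is smooth of pure dimension $D_\pm-D(S,x)$, and the fibers of $p_\pm$ over $A_x$ are isomorphic.
\end{lemma}

\begin{proof}
The last assertion follows from the action of $G_{0,\CC}$.
For $+$, we have $A_x=\fa_{+,\CC}$, and $D_+-D_c=\dim\g_{-2}^+$ since $\g_{-2}^+\subset[\g_0,\ph]$.

For $-$, the flow of $Z$ contracts $\fa_-$ to $\ph$.
Hence $\dim[\g_{-k},x]\geq\dim[\g_{-k},\ph]$, with equality for all $k>0$ by the assumption on $\nu$.
It follows that
\[
D_--D(S,x)=\dim[\g_0,x]-\dim(\g_{-2}/\g_{-2}^-).
\]
The $G_0$-orbits are transversal to $\fa_-$ at $\ph$, and hence everywhere.
So the right side is $\dim A_x$.
\end{proof}

\section{Multiplicity spaces and finite $W$-algebras}

In this section we fix $(e,h,\ph)$ and $Z$, and describe $\cl F_\infty$.
Put $A:=\exp\RR Z$, let $\chi$ be the linear form $i\langle\ph,\cdot\rangle$, and let $\cl Y^Z:=\cl Y\cap\g_\CC^Z$.

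\subsection{Multiplicity spaces}

Let $\omega_t$ be the Kirillov representation of $U_t$ attached to $\ph$.
The $\omega_t$-isotypic part of $\cl F_t$ has the form $\omega_t\otimes\cl K_t$.
Through the Weil representation, the centralizer of $(S_t,\ph)$ acts unitarily on $\cl K_t$.
Let $\cl K_t^p$ be the closed span of the eigenvectors of $A$ in $\cl K_t$, and put $\cl K:=\cl K_0^p$.
Note that $\cl K$ does not change when $Z$ is replaced by $-Z$.

\begin{lemma}\label{lem:transport}
Theorem \ref{thm:wall} identifies all the spaces $\cl K_t^p$ with $\cl K$, as representations of $L$ up to characters.
Moreover, $\cl F_\infty=\omega_\infty\otimes\cl K$.
\end{lemma}

\begin{proof}
Let $c$ be critical.
By Kirillov's theory, $\omega_\pm$ is induced from the extension of $\omega_c$ to $U_{\pm,\ph}=(G_0^\pm)_\ph\ltimes U_c$, and its spectrum on $N$ is $G_0^\pm\ph$.
By Theorem \ref{thm:wall} and Fact \ref{fact:Duflo}, $\cl K_\pm$ is the space of $(G_0^\pm)_\ph$-invariant vectors in $\cl K_c$.
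The group $(G_0^\pm)_\ph$ is contracted by $A$, so it fixes every eigenvector of $A$ by Mautner's lemma.
Hence $\cl K_\pm^p=\cl K_c^p$.

For $t=\infty$, the subalgebra $\g_{\geq2}$ contains the nilradical $\bigoplus_{j>0}\g_{i,j}$ defined by $Z$.
Thus $U_\infty$ acts through the Heisenberg group of $\g_{1,0}$, and $\cl F_\infty=\omega_\infty\otimes\cl K_\infty$.
The map $T$ factors through the coinvariants of this nilradical.
Since $V$ has an infinitesimal character, a non-zero polynomial in $Z$ annihilates these coinvariants.
So $A$ has pure point spectrum on $\cl F_\infty$.
As $A$ centralizes $\g_{1,0}$, we get $\cl K_\infty=\cl K_\infty^p$.
\end{proof}

For $\eta\in\cl K$, let $T_{t,\eta}\colon V\to\omega_t^\infty$ be the composition of $T$ with the projection onto $\omega_t\otimes\eta$.
It is continuous and $U_t$-equivariant, and it is non-zero if $\eta\neq0$.

\subsection{Finite $W$-algebras}

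In this subsection, $\g$ is graded by $h$.
Let
\[
W:=\bigl(\univ\g/(\g_{\geq2}-\chi)\univ\g\bigr)^{U_0},
\]
where $\g_{\geq2}-\chi$ denotes the set of elements $X-\chi(X)$.
Let $\m$ be the sum of $\g_{\geq2,\CC}$ and a Lagrangian subspace of $\g_{1,\CC}$, so that $2\dim\m=\dim G\ph$.

\begin{fact}\label{fact:W}
\begin{enumerate}
\item \cite{GG} For the Kazhdan filtration, $\gr W=\CC[\cl S_\CC]$.
The natural map $W\to(\univ\g/(\m-\chi)\univ\g)^\m$ is an isomorphism.
\item \cite[Appendix]{Pr}, \cite{GG} Taking $(\m,\chi)$-eigenvectors is an equivalence from right $\univ\g$-modules on which $\m-\chi$ is locally nilpotent to right $W$-modules.
Write $\Sk$ for its inverse.
As an $\m$-module twisted by $-\chi$, the module $\Sk(M)$ is $M\otimes\CC[\exp\m]$.
If $M$ is finitely generated, then $\GK\Sk(M)\leq\GK M+\dim\m$.
\item \cite[Theorem 1.2.2]{Lo} The ideal $J^\dagger:=\Ann\Sk(M)$ depends only on $J=\Ann_WM$, and $\cl V(J^\dagger)\supset G_\CC\cl V(J)$.
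\item \cite[Section 2]{BGK} The algebra defined in the same way with left ideals is isomorphic to $W$.
Thus (2) and (3) have counterparts for left $W$-modules.
\end{enumerate}
\end{fact}

The space $\cl W:=\Hom_{U_0}(V,\omega_0^\infty)$ is a right $W$-module.
Composition with the $(\m,\chi)$-equivariant functional on $\omega_0^\infty$ embeds it into the continuous dual of $V$.

\begin{lemma}\label{lem:faithful}
Let $J$ be the annihilator of a non-zero submodule $M$ of $\cl W$.
Then $\cl V(J)\subset\cl Y$ and $\dim\cl V(J)=\dim\OO-\dim G\ph$.
\end{lemma}

\begin{proof}
The module $\Sk(M)$ embeds into the continuous dual of $V$.
Hence the $G$-stable subspace $J^\dagger V$ is not dense, and so it is zero.
Thus $J^\dagger=\Ann V$ and $\cl V(J)\subset\cl Y$.
It remains to show that $d:=\dim\cl V(J)+\dim G\ph\geq\dim\OO$.
Passing to a submodule of $M$, we may assume that $J$ is prime.

Let ${}^\dagger\!J$ be the counterpart of $J^\dagger$ for left modules.
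By Fact \ref{fact:W} (3) and the transversality of $\cl S$, we have $\dim\cl V({}^\dagger\!J)\geq d$.
Applying $\Sk$ for $\g\oplus\g$ to the bimodule $W/J$, we get a $\univ\g$-bimodule of Gelfand--Kirillov dimension at most $d$.

Choose a non-zero subbimodule whose annihilator in $\univ{\g\oplus\g}$ is prime.
It corresponds to a non-zero ideal of the prime ring $W/J$.
Therefore its left and right annihilators are ${}^\dagger\!J$ and $J^\dagger$.
A prime ideal of $\univ{\g\oplus\g}$ with an infinitesimal character is primitive, and is generated by its intersections with the two factors.
The Gabber--Joseph inequality $\GK(\cl U/\Ann E)\leq2\GK E$ \cite[Theorem 9.11]{KL} now gives
$\dim\cl V({}^\dagger\!J)+\dim\OO\leq2d$.
Hence $\dim\OO\leq d$.
\end{proof}

\subsection{Elements of non-zero weight}

The algebra $W$ is graded by the weights of $\ad Z$.

\begin{proposition}\label{prop:weights}
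If $\eta\in\cl K$ and $\theta\in W$ has non-zero weight, then $T_{0,\eta}\circ\theta=0$.
In particular, if $\cl K\neq0$, then $\dim\cl Y^Z=\dim\OO-\dim G\ph$.
\end{proposition}

\begin{proof}
The second assertion follows from the first and Lemma \ref{lem:faithful}.
Indeed, the elements of $\cl W$ annihilated by all elements of non-zero weight form a submodule, and the variety of its annihilator lies in $\cl Y^Z$.
For the first assertion we may assume that $\theta$ has positive weight, since $\cl K$ is the same for $Z$ and $-Z$.

\emph{Step 1: root exchange.}
Fix a Lagrangian subspace $\lie y\subset\g_{1,0}$.
For non-critical $t$, put $\m_t:=\g^t_{>1}\oplus\lie y$.
Then $\m_t+\lie u_t^\ph$ is a polarization of $\lie u_t$ at $\ph$.
Let $\xi_t$ be the composition of $T_{t,\eta}$ with evaluation at the identity in the corresponding induced model of $\omega_t$.
It is an $(\m_t,\chi)$-equivariant functional on $V$.

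At a critical value $c$, the subalgebras $\m_\pm+\lie u_c^\ph$ are polarizations of $\lie u_c$.
By Theorem \ref{thm:wall} and induction in stages, $\xi_\pm$ is the composition of $T_{c,\eta}$ with evaluation in these models.
For $c>0$ we have $\g_1^-\cap\g^\ph=0$.
So the intertwining integral between the two models \cite{Lion} gives, up to a constant,
\begin{equation}\label{eq:exchange}
\xi_-(u)=\int_{\g_1^-}\xi_+(\pi(\exp X)u)\,dX.
\end{equation}

We need a little more than convergence.
Let $\cl D_t$ be the right $\univ\g$-module of continuous functionals on $V$ annihilated by a power of $\m_t-\chi$.
For $\xi\in\cl D_+$, put $F_{\xi,u}(X):=\xi(\pi(\exp X)u)$ on $\g_1^-$.
This function has polynomial growth, of an order independent of $u$.
For $Y\in\g_1^+$ we have $\Ad(\exp X)Y\in\m_+$, and hence
\[
F_{\xi,Yu}(X)=\chi([X,Y])F_{\xi,u}(X)+\sum_kf_k(X)F_{\xi_k,u}(X).
\]
Here the $f_k$ are polynomials, and the $\xi_k$ are annihilated by a lower power of $\m_+-\chi$.
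The functions $\chi([\cdot,Y])$ span the dual of $\g_1^-$.
By induction on that power, $F_{\xi,u}$ is a Schwartz function depending continuously on $u$.

For a polynomial $f$, the functional $u\mapsto\int fF_{\xi,u}$ lies in $\cl D_-$.
Indeed, as $\xi$ runs through a finite-dimensional $\m_+$-module, these functionals span a quotient of the $\m_-$-module algebraically induced from $\m_+\cap\m_-$.

Let $\m$ and $\xi$ denote $\m_t$ and $\xi_t$ for small $t>0$.
This $\m$ is of the kind used in Fact \ref{fact:W}, so it suffices to show $\xi\circ\theta=0$.
Write $\m=\m'\oplus\lie r$, where $Z$ is non-negative on $\m'$ and negative on $\lie r$.
Then $\m'\subset\m_\infty$, and $\lie r$ is the sum of the spaces $\g_1^-$ over all $c>0$.
Composing the formulas \eqref{eq:exchange}, we obtain an iterated integral over $R:=\exp\lie r$,
\[
\xi(u)=\int_R\xi_\infty(\pi(r)u)\,dr.
\]

\emph{Step 2: integration by parts.}
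Let $\cl Q:=\univ\g/(\m'-\chi)\univ\g$, and let $\cl P$ be the space of polynomial maps $R\to\cl Q$.
It is a right $\univ\g$-module by $(P\cdot b)(r)=P(r)\Ad(r)b$.
By Step 1, the iterated integral
\[
\Lambda_P(u):=\int_R\xi_\infty(P(r)\pi(r)u)\,dr
\]
converges, and $P\mapsto\Lambda_P$ is a homomorphism with $\Lambda_1=\xi$.

Each integrand is a Schwartz function of its own variable, so integration by parts is allowed.
Hence $\Lambda$ vanishes on the submodule $\cl P_0$ spanned by the maps
\[
r\mapsto\tfrac{d}{ds}P(\exp(sY)r)|_{s=0}+P(r)Y\qquad(Y\in\lie r,\ P\in\cl P).
\]
By the Poincar\'e--Birkhoff--Witt theorem, $\cl Q=\cl C\otimes\univ{\lie r}$ for an $\ad Z$-stable subspace $\cl C$.
Therefore $\cl P/\cl P_0\simeq\CC[R]\otimes\cl C$.
On this quotient, $Y\in\lie r$ acts by minus the left invariant vector field on $R$.
So the $\lie r$-invariant classes are exactly the constants in $\cl C$.

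The class of $1$ is an $(\m,\chi)$-eigenvector.
To see this, let $Y\in\m$ and decompose $\Ad(r)Y$ along $\m'\oplus\lie r$.
The first component equals $\chi(Y)$ in $\cl Q$.
The second is the vector field of $Y$ on $R\simeq\exp\m'\backslash\exp\m$.
Its class is minus its divergence, which is zero.

Consequently the class of $1\cdot\theta$ is $\lie r$-invariant.
It is therefore a constant $b\in\cl C$ of the same weight as $\theta$.
An element of $\univ\g$ of positive weight lies in $(\bigoplus_{j>0}\g_{i,j})\univ\g$, which annihilates $\xi_\infty$.
Thus $\xi\circ\theta=\Lambda_b=0$.
\end{proof}

\subsection{Reductive subgroups}

\begin{proposition}\label{prop:reductive}
Let $L'$ be a reductive subgroup of $L$ whose complexification has an open orbit in every irreducible component of $\cl Y^Z$.
Then $\cl K|_{L'}$ is a finite direct sum of irreducible representations $\sigma$.
Each $\Omega(\sigma)$ contains $\pr_{\lie l'}(x)$ for some $x\in\cl Y^Z$ whose $L'_\CC$-orbit has dimension $\dim\cl Y$.
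\end{proposition}

For $\ph=Z=0$, we have $L=G$, $\cl K=\cl H$ and $\cl Y^Z=\overline\OO$.
So the proposition contains Theorem \ref{thm:main} for reductive $G$ and $H$.

\begin{proof}
We may assume that $L'$ is connected and $\cl K\neq0$.
Every component of $\cl Y^Z$ contains $\ph$, so all $L'_\CC$-invariant regular functions on $\cl Y^Z$ are constant.

We first show that $\Phi:=\pr_{\lie l'}\colon\cl Y^Z\to(\lie l'_\CC)^*$ is finite.
Suppose $\Phi(x)=0$.
The symplectic leaf of $x$ in $\cl S_\CC\cap\g_\CC^Z$ lies in $\cl Y^Z$, and $\Phi$ is its moment map.
So $d\Phi$ maps its tangent space at $x$ onto $(\lie l'_x)^\perp$.
Homogeneous invariants of positive degree vanish on the image of $\Phi$, and hence on $(\lie l'_x)^\perp$.
By Lemma \ref{lem:parabolic}, $x$ is fixed.
Invariants separate fixed points, so $x=\ph$.
As $\Phi$ is homogeneous for the Kazhdan grading, it is finite.

An element $X\in\lie l'$ acts on $\omega_0^\infty$ as a quadratic expression $q(X)$ in $\g_1$.
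The map $\Theta(X):=X-q(X)$ is a Lie algebra homomorphism $\lie l'\to W$ with symbol $\Phi$, and $[\Theta(X),\cdot]=\ad X$.
Through $\Theta$, the map $\eta\mapsto T_{0,\eta}$ embeds the conjugate of the $\lie l'$-module $\cl K^\infty$ into $\cl W$.
Let $\cl A$ be the quotient of $W$ that acts faithfully on the submodule generated by the image.

By Proposition \ref{prop:weights}, the variety of $\gr\cl A$ lies in $\cl Y^Z$.
So $\cl A$ is finitely generated over $\univ{\lie l'}$, with associated variety in $\Phi(\cl Y^Z)$, and $\cl A^{\lie l'}$ is finite dimensional.
Hence only finitely many infinitesimal characters occur in $\cl K$.
It follows that $\cl K$ is a direct sum of irreducible representations $\sigma$, and that $\Omega(\sigma)\subset\Phi(\cl Y^Z)$.

Let $M\subset\cl W$ be the image of the Harish-Chandra module of such a $\sigma$.
As an $\lie l'$-module, $M\cl A$ is a quotient of $M\otimes F$ with $F$ finite dimensional.
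Since $W/\Ann(M\cl A)$ is finite over the image of $\univ{\lie l'}$, its Gelfand--Kirillov dimension is at most $\dim\Omega(\sigma)$.
Lemma \ref{lem:faithful} gives $\dim\Omega(\sigma)\geq\dim\cl Y$.
So equality holds, and the assertion on $\Omega(\sigma)$ follows.

It remains to bound the number of summands.
Let $\sigma_1,\dots,\sigma_k\subset\cl K$ be orthogonal.
Choose maximal compact subgroups $K'\subset L'$ and $K\subset G$ with $K'\subset K$.
Take the vacuum vector of $\omega_0$ for a $K'$-invariant complex structure on $\g_1$.
Pairing $Tu$ with it and projecting gives a map
\[
\rho\colon V_K\to(\sigma_1\oplus\dots\oplus\sigma_k)_{K'}.
\]
This map intertwines $\Theta(X)$ with $X$.
It annihilates $(\m-\chi)V_K$ for a complex subalgebra $\m$ as in Fact \ref{fact:W}.
Its image is dense and $K'$-stable, so it is surjective.

Put $\lie i:=(\m-\chi)\univ\m$.
By Fact \ref{fact:W} (2), applied to the functionals on $V_K$ annihilated by a power of $\lie i$, the module $V_K/\lie i^nV_K$ is free over $\univ\m/\lie i^n$ for every $n$.
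Since $\bigcap_n\lie i^n=0$, vectors with linearly independent images under $\rho$ are independent over $\univ\m$.

Each $\sigma_i$ has Gelfand--Kirillov dimension $d:=\frac12\dim\cl Y$, and $V_K$ has Gelfand--Kirillov dimension $\frac12\dim\OO=d+\dim\m$ \cite{Vo}.
Choose a finite-dimensional subspace $F_0\subset V_K$ whose image contains a generator of each $\sigma_i$.
With $\cl U_n$ the standard filtration, we get for large $n$
\[
\dim\cl U_{3n}(\g)F_0\geq\dim\cl U_n(\m)\cdot\dim\bigl(\cl U_n(\lie l')\rho(F_0)\bigr)\geq\frac{k\,n^{d+\dim\m}}{2\,d!\,(\dim\m)!}.
\]
The leading coefficient of the left side is determined by the Bernstein degree of $V_K$, and does not depend on $F_0$.
Therefore $k$ is bounded.
\end{proof}

\section{Restrictions of finite length}

We use the same induction twice.
Given $(S,\ph)$, write $S=S_1$.
We argue by descending induction on $\dim G\ph$.
For fixed $\ph$ and $Z$, we descend through the finitely many positive critical values and the intervals they bound, starting from $t=\infty$.
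By \eqref{eq:affine}, a pair $(S_c,x)$ with $x\in\fa_-$ is either conjugate to $(S_c,\ph)$ or has a larger nilpotent orbit.
So it precedes $(S_-,\ph)$ in this induction.

\subsection{The vanishing theorem}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
We show that $\cl F_t\neq0$ implies $\dim\cl X_t\geq D_t$.

For $t=\infty$, Lemma \ref{lem:transport} and Proposition \ref{prop:weights} give $\dim\cl Y^Z=\dim\OO-\dim G\ph$.
Since $\cl Y^Z\subset\ph+\g_{>-2,\CC}$, the claim follows from \eqref{eq:product}.

Let $c>0$ be critical.
If $\cl F_c\neq0$, then $\cl F_+\neq0$ by Theorem \ref{thm:wall}.
Hence $\dim\cl X_+\geq D_+$, and Lemma \ref{lem:dimension} gives $\dim\cl X_c\geq D_c$.

If $\cl F_-\neq0$, then $\cl F_{S_c,x}\neq0$ for some $x\in\fa_-$ with $\nu(S_c,x)=\nu(S_c,\ph)$.
Hence $\dim\cl X(S_c,x)\geq D(S_c,x)$, and Lemma \ref{lem:dimension} gives $\dim p_-^{-1}(A_x)\geq D_-$.
\end{proof}

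\subsection{Parabolic subgroups}

We call $(S,\ph)$ \emph{generic} if $\dim\cl X(S,\ph)=D(S,\ph)$ and $Q_\CC$ has a dense orbit $\cl X^\circ$ in $\cl X(S,\ph)$.
The group $Q_\CC$ may be disconnected.

\begin{proposition}\label{prop:parabolic}
Assume Theorem \ref{thm:main} for all Nash groups whose Levi factors have dimension less than $\dim G$.
Let $(S,\ph)$ be generic, with $S$ non-central.
Then $\cl F_{S,\ph}$ is a finite direct sum of irreducible representations $\sigma$ of $Q$ with $\Omega(\sigma)\subset\pr_{\lie q}(\cl X^\circ)$.

In particular, Theorem \ref{thm:main} holds for the parabolic subgroups of $G$.
\end{proposition}

\begin{proof}
For the last assertion, take $\ph=0$ and a small element $S$ defining a given proper parabolic subgroup $P$.
Then $Q=P$ and $\cl X(S,0)=\overline\OO$.
Also $\mu_{u,u}=\|u\|^2\delta_0$, so $\cl F_{S,0}=\pi|_P$.
We prove the first assertion by induction.

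\emph{The case $t=\infty$.}
The projection to $\g_\CC^Z$ maps $\cl X_\infty$ onto
\[
\overline\OO\cap\Bigl(\ph+\bigoplus_{i\geq-1}\g_{i,0,\CC}\Bigr)\simeq(U_\infty\cap G^Z)_\CC\times\cl Y^Z;
\]
see \cite[Lemma 2.1]{GG} for the isomorphism.
This gives a surjection $\cl X_\infty\to\cl Y^Z$ that is $U_{\infty,\CC}$-invariant and $L_\CC$-equivariant.
So $L_\CC$ has a dense orbit in $\cl Y^Z$.

By Lemma \ref{lem:transport} and Proposition \ref{prop:reductive}, $\cl F_\infty$ is a finite sum of irreducible representations $\omega_\infty\otimes\sigma$.
Let $x$ be the point given by that proposition.
Then $x|_{\lie u_\infty}=\ph|_{\lie u_\infty}$, so $\pr_{\lie q}(x)\in\Omega(\omega_\infty\otimes\sigma)$ by \eqref{eq:orbit}.
By \eqref{eq:product}, the orbit $Q_\CC x$ has dimension $D_\infty$.
Hence $x\in\cl X^\circ$.

\emph{The case $t=c>0$.}
The group $Q_+$ is transitive on $\fa_+$ with stabilizer $Q_c$, and the same holds over $\CC$.
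By \eqref{eq:fibration} and Lemma \ref{lem:dimension}, the pair $(S_+,\ph)$ is generic and $\cl X_+^\circ\cap\cl X_c=\cl X_c^\circ$.
By Theorem \ref{thm:wall}, $\cl F_+=\Ind_{Q_c}^{Q_+}\cl F_c$.
The assertion for $\cl F_c$ follows from that for $\cl F_+$, by Fact \ref{fact:Duflo} and \eqref{eq:orbit} for the subgroup $N$.

\emph{The case of the interval just below $c$.}
Let $A^\circ:=p_-(\cl X_-^\circ)$.
It is a $Q_{-,\CC}$-orbit, open and dense in the image of $p_-$.
Consider a manifold $\fa_-\cap G_0x$ that contributes to $\cl F_-$ in Theorem \ref{thm:wall}.
By Theorem \ref{thm:vanishing} and Lemma \ref{lem:dimension}, $p_-^{-1}(A_x)$ has dimension $D_-$.
So it meets $\cl X_-^\circ$, and $A^\circ$ is open and dense in $A_x$.

Hence, up to a null set, this manifold is the set of real points of $A^\circ$.
That set is a finite union of $Q_-$-orbits $Q_-x_k$, each of them open in it.
We obtain
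\[
\cl F_-\simeq\bigoplus_k\Ind_{Q_{-,x_k}}^{Q_-}\cl F_{S_c,x_k},
\]
unless $\cl F_-=0$.

Fix $x=x_k$.
The set $\cl X_-^\circ\cap p_-^{-1}(x)$ is a single orbit of $(Q_{-,\CC})_x$, and is dense in $\cl X(S_c,x)$.
In particular, $(S_c,x)$ is generic.
By induction, $\cl F_{S_c,x}$ is a finite sum of irreducible representations $\sigma$ of the group $Q'$ attached to $(S_c,x)$.
The subgroup $Q_{-,x}\subset Q'$ has open complex orbits with dense union in each $\Omega(\sigma)$.

The Levi factors of $Q'$ have dimension at most $\dim G_0<\dim G$.
So Theorem \ref{thm:main} applies to $Q_{-,x}\subset Q'$.
Thus $\cl F_{S_c,x}|_{Q_{-,x}}$ is a finite sum of irreducible representations whose orbits lie in the projection of $\cl X_-^\circ\cap p_-^{-1}(x)$.
By Fact \ref{fact:Duflo} and \eqref{eq:orbit}, they induce irreducible representations of $Q_-$ whose orbits lie in $\pr_{\lie q_-}(\cl X_-^\circ)$.
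\end{proof}

\subsection{Arbitrary subgroups}\label{subsect:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use induction on the dimension of a Levi factor of $G$, and then on $\dim G$.
We may assume that $G$ and $H$ are connected and $H\neq G$.
If $H\subset H_1\subset G$, the theorem for $(G,H_1)$ and $(H_1,H)$ implies it for $(G,H)$.
So we may assume that $H$ is maximal among the proper connected Nash subgroups.

Suppose first that $H$ contains a normal unipotent subgroup $N$ of $G$ that does not act by scalars.
Write $\pi=\Ind_{G_\ell N}^G(\sigma\otimes\omega_\ell)$.
Then $\dim G_\ell<\dim G$.
The group $H_\CC$ has an open orbit in $G_\CC\ell$.
Hence finitely many open orbits $H\ell_k$ cover $G\ell$ up to a null set, and
\[
\pi|_H\simeq\bigoplus_k\Ind_{H_{\ell_k}N}^H(\sigma_k|_{H_{\ell_k}}\otimes\omega_{\ell_k}),
\]
where $\sigma_k$ is a conjugate of $\sigma$.

Since $H_\CC\ell_k$ is open, $\Omega^\circ$ is dense in the fiber of $\Omega(\pi)$ over $\ell_k$.
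Since $N\subset H$, a point $x$ of this fiber lies in $\Omega^\circ$ exactly when the $H_{\ell_k,\CC}$-orbit of $x|_{\g_{\ell_k}}$ is open in its coadjoint orbit.
So the induction hypothesis applies to $\sigma_k|_{H_{\ell_k}}$.
We conclude by Fact \ref{fact:Duflo} and \eqref{eq:orbit} for $H$.

We may now assume that all such subgroups $N$ act by scalars.
Let $U$ be the unipotent radical of $G$.

Suppose $U\subset H$.
Then $U$ acts by scalars, and we are reduced to the case where $G$ is reductive.
By \cite{BT}, $H$ is either reductive or the identity component of a parabolic subgroup.
These cases are Propositions \ref{prop:reductive} and \ref{prop:parabolic}.

Suppose $U\not\subset H$.
Then $HU=G$ by maximality.
Since $U$ is nilpotent, $H[U,U]\neq G$, and therefore $[U,U]\subset H$.
So $N:=H\cap U$ is normal in $G$, and it acts by a character $e^{i\ell_0}$.
We have $H=L\ltimes N$ for a Levi factor $L$ of $G$.
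The $L$-module $\lie v:=\lie u/\lie n$ is irreducible, again by maximality.
Hence the form $\ell_0([\cdot,\cdot])$ on $\lie v$ is zero or non-degenerate.
The group $N$ acts trivially on $\Omega(\pi)$, so $L_\CC$ has a dense orbit there.

Assume that the form is zero.
Then $\pi$ is induced from the stabilizer $L_\ell U$ of a character $\ell$ of $\lie u$.
By \eqref{eq:orbit}, $\pr_{\lie l}\Omega(\pi)$ contains a translate of $\lie l_\ell^\perp$.
Invariant polynomials are constant on this translate, so the homogeneous ones of positive degree vanish on $\lie l_\ell^\perp$.
By Lemma \ref{lem:parabolic}, $\ell$ is fixed by $L$.
Thus $U$ acts by scalars, and $\pi|_H$ is irreducible with orbit $\pr_{\lie h}\Omega(\pi)$.

Assume finally that the form is non-degenerate.
Then $\pi=\omega\otimes\tau$, where $\omega$ is the Weil representation for $\lie v$ and $\tau$ is an irreducible representation of $L$.
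We have $\Omega(\pi)\simeq\lie v_\CC\times\OO_\tau$.
The two irreducible components of $\omega|_{\mathrm{Mp}(\lie v)}$ are attached to the minimal nilpotent orbit, which is the image of $\lie v_\CC\setminus\{0\}$ under the moment map.
The theorem now follows from Proposition \ref{prop:reductive}, applied to the diagonal subgroup $L$ of $\mathrm{Mp}(\lie v)\times L$.
\end{proof}

\end{document}
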